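# The forbidden intersection problem for permutations has threshold $n/4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a family of permutations of $[n]$ in which no two members agree on exactly $t-1$ points. We prove that $|\mathcal F|\le (n-t)!$ for $t\le(1/4-\varepsilon)n$ and large $n$, and that this bound fails for $t\ge n/4+n/\log n$. It was previously known for $t\le cn/\log n$. We also show that the weaker bound $(1+o(1))(n-t)!$ has a different threshold, namely $\frac{5-\sqrt5}{10}\,n$.

## 1. Introduction

Let $\Sigma_n$ be the set of permutations of $[n]$. We identify a permutation with its graph, a set of $n$ *cells* of $[n]^2$. A family of sets is *$\ell$-avoiding* if no two members, equal or not, share exactly $\ell$ elements. It is *$t$-intersecting* if any two members, equal or not, share at least $t$ elements. A *$t$-star* consists of the $(n-t)!$ permutations with $t$ prescribed values.

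Ellis [3] conjectured that a $(t-1)$-avoiding family in $\Sigma_n$ has at most $(n-t)!$ members when $n\ge n_0(t)$, and proved this for $t=2$. The bound has since been proved in the following ranges:

- $t=O(\log n/\log\log n)$, by Ellis and Lifshitz [4];
- $t\le c(n/\log n)^{1/3}$, by Kupavskii and Zakharov [13, Theorem 2(ii)];
- $t\le cn/\log n$, by Keller, Lifshitz and Sheinfeld [11].

The last is the best previous result. It is deduced from a theorem on pairs of families that is false for $t\ge(1+\varepsilon)n/\log_2n$. For linear $t$, Keevash and Long [9] proved a bound of the form $(n!)^{1-\delta}$. The easier $t$-intersection problem was solved for all $t$ and large $n$ by Keller, Kupavskii, Lifshitz and Sheinfeld [10].

Ellis and Lifshitz asked for the largest $t=t(n)$ for which the bound $(n-t)!$ holds. The paper [11] gives counterexamples with $t=n/2-\Theta(n/\log n)$ and asks whether any exist for substantially smaller $t$. We show that $t(n)=(1/4+o(1))n$.

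**Theorem 1.**

(a) *For every $\varepsilon>0$ there is $n_0$ such that the following holds for $n\ge n_0$ and $1\le t\le(1/4-\varepsilon)n$. Every $(t-1)$-avoiding $\mathcal F\subset\Sigma_n$ has $|\mathcal F|\le(n-t)!$, with equality only for $t$-stars.*

(b) *For large $n$ and $n/4+n/\log n\le t<n$, there is a $(t-1)$-avoiding family in $\Sigma_n$ with more than $(n-t)!$ members.*

Stars remain almost optimal somewhat longer. Put
$$\tau=\frac{5-\sqrt5}{10}=0.27639\ldots,\qquad\text{so that}\qquad (1-2\tau)^2=\tau(1-\tau)=\tfrac15 .$$

**Theorem 2.** *For every $\varepsilon>0$ there are $c>0$ and $n_0$ such that the following hold for $n\ge n_0$.*

(a) *Let $1\le t\le(\tau-\varepsilon)n$ and let $\mathcal F\subset\Sigma_n$ be $(t-1)$-avoiding. Then $\mathcal F$ can be made $t$-intersecting by deleting at most $e^{-cn}(n-t)!$ members. If $|\mathcal F|\ge\frac23(n-t)!$, then all but at most $e^{-cn}(n-t)!$ members lie in one $t$-star. In particular, $|\mathcal F|\le(1+e^{-cn})(n-t)!$.*

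(b) *For $(\tau+\varepsilon)n\le t\le n/2$ there is a $(t-1)$-avoiding family of size $(2-o(1))(n-t)!$.*

**Outline.** Section 4 finds the structure of $\mathcal F$ up to factors $n^{o(n)}$. Section 5 cuts $\mathcal F$ into spread pieces, as in [13], and shows that many *large* intersections between two pieces force an intersection of size *exactly* $t-1$. Section 6 produces large intersections by coupling random permutations. It treats many pieces at once, which is how we pass the barrier at $n/\log n$. Sections 7 and 8 complete the proofs.

Throughout, $k=n-t$ and $\ell=t-1$, and logarithms are natural.

## 2. The constructions

**Proof of Theorem 1(b).** Let $A=[t]$, and let $\mathcal A$ be the star of permutations fixing $A$ pointwise.

If $n\le 3t-2$, the shift $x\mapsto x+t \pmod n$ agrees with each member of $\mathcal A$ on at most $\max(0,n-2t)\le t-2$ points. So it can be added to $\mathcal A$.

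Now let $n\ge3t-1$. Choose $B,C$ with $A,B,C$ disjoint, $|B|=t$ and $|C|=t-1$. Choose $A'\subset A$ of size $t-1$. Let $\mathcal B$ consist of the permutations that fix $B$ pointwise and interchange the sets $A'$ and $C$. This family is $t$-intersecting, and
$$|\mathcal B|=(t-1)!^2\,(k-2t+2)!\ge3^{-k}k!.$$
Put $g=4t-n-3$, and delete from $\mathcal A$ the permutations with at least $g$ fixed points in $B$. A remaining $\sigma\in\mathcal A$ and any $\pi\in\mathcal B$ disagree everywhere on $A'\cup C$, so
$$|\sigma\cap\pi|\le(g-1)+(n-3t+2)=t-2.$$
Thus we may add $\mathcal B$. We deleted at most $\binom tg(k-g)!\le k!/g!$ permutations. This is less than $|\mathcal B|$, since $g\ge 4n/\log n-3$ gives $g!>3^n$. ∎

**Proof of Theorem 2(b).** Partition $[n]=A\cup B\cup C$ with $|A|=|B|=t$. A random permutation fixing $A$ pointwise has $O(1)$ fixed points in $B$ on average. The number of points of $C$ that it maps into $C$ is hypergeometric with mean $(n-2t)^2/(n-t)\le\tau n$.

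So $(1-o(1))k!$ of these permutations have at most $\varepsilon n/4$ fixed points in $B$ and map at most $(\tau+\varepsilon/4)n$ points of $C$ into $C$. Take this family together with its analogue with $A$ and $B$ interchanged. Each is $t$-intersecting, and members of different families agree on at most $(\tau+3\varepsilon/4)n<t-1$ points. ∎

## 3. Conventions and tools

From now on, fix $0<\varepsilon<1/10$, assume $1\le t\le(\tau-\varepsilon)n$, and put
$$h=t+\lceil\varepsilon n/4\rceil,\qquad r=\lfloor\varepsilon n/4\rfloor .$$
We argue along an arbitrary sequence of instances with $n\to\infty$, and $n$ is always large. When a lemma is applied to many families at once, its $o(\cdot)$ terms are uniform, since we may apply it to the worst family for each $n$.

A *matching* is a set of cells in distinct rows and columns. The *square* of a matching $S$ is formed by the rows and columns that $S$ does not meet. We write $\Omega(S)$ for the set of perfect matchings of this square.

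For a family $\mathcal G$, let $\mathcal G[E]=\{G\in\mathcal G:E\subset G\}$ and $\mathcal G(E)=\{G\setminus E:G\in\mathcal G[E]\}$. A nonempty $\mathcal G$ is *$R$-spread* if $|\mathcal G[E]|\le R^{-|E|}|\mathcal G|$ for all $E$. If $\mathcal G[E]\neq\emptyset$ and $C\supset E$ maximizes $|\mathcal G[C]|R^{|C|}$, then $\mathcal G(C)$ is $R$-spread.

We use the following known results.

**(T1) Spread lemma** ([1], in the form [13, Theorem 4]). For large $n$, let $\mathcal G$ be a $\sqrt n$-spread family of sets of size at most $n$. A random set containing each element independently with probability $1/3$ contains a member of $\mathcal G$ with probability at least $3/4$.

**(T2) Shearer's inequality** [7]. Let $X$ be a random element of $[n]^V$. Let $J\subset V$ be a random set containing each element with probability $p$. Then the entropies satisfy $\mathbb E_J\mathsf H(X_J)\ge p\,\mathsf H(X)$. In particular, if a subset of $[n]^V$ has density $\alpha$ and its projection to $J$ has density $\alpha_J$, then $\mathbb E\log\alpha_J\ge p\log\alpha$.

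**(T3) Almost equal primes** [8]. Every large odd $u$ is a sum of three primes, each $(1/3+o(1))u$. Hence every $u\ge u_0$ is a sum of three or four primes greater than $u/5$. (For even $u$, first subtract a prime in $(u/5,u/4]$.)

**(T4) Maurey's inequality** [14]. If two subsets of $\Sigma_m$ are at Hamming distance at least $d$, then one of them has density at most $2e^{-c'd^2/m}$. Here $c'>0$ is absolute.

**(T5) Carlen–Lieb–Loss inequality** [2]. For uniform $\sigma\in\Sigma_m$ and functions $f_i:[m]\to[0,\infty)$,
$$\mathbb E\prod_i f_i(\sigma(i))\le\prod_i\Big(\frac1m\sum_xf_i(x)^2\Big)^{1/2}.$$

## 4. Codes with one forbidden agreement

A *code* of length $m$ is a set $\mathcal C\subset[n]^V$, where $V\subset[n]$ and $|V|=m$. We view words as sets of cells. For $I\subset V$, write $x_I$ for the restriction of a word and $\mathcal C_I=\{x_I:x\in\mathcal C\}$.

A set $Z\subset V$ is *redundant* for $\mathcal C$ if $x_{V\setminus Z}$ determines $x\in\mathcal C$. Subsets of redundant sets are redundant.

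The first lemma combines the Frankl–Wilson method [6] with (T3), an idea used by Keevash and Long [9].

**Lemma 3.** *There is an absolute constant $0<c_0\le1/5$ with the following property. Every $a$-avoiding code $\mathcal C$ of length $m>a\ge0$ has a subcode of size at least $4^{-m}|\mathcal C|$ with a redundant set of size at least $c_0\min(a,m-a)$. Consequently, $\mathcal C$ can be partitioned into at most $5^n$ classes, each with a redundant set of that size.*

*Proof.* First let $p$ be prime, and let $\mathcal D\subset[n]^T$ with $p\le|T|<2p$ have no two words at Hamming distance $p$. For $x\in\mathcal D$, the function $y\mapsto1-d(x,y)^{p-1}$ from $\mathcal D$ to $\mathbb F_p$ is the indicator of $x$. It lies in the span of the indicators of the events $y_I=z$, where $|I|=p-1$ and $z\in\mathcal D_I$. Hence
$$|\mathcal D|\le\sum_{I\subset T,\ |I|=p-1}|\mathcal D_I|.\tag{1}$$

Put $u=m-a$. If $u\ge u_0$, write $u=p_1+\dots+p_w$ as in (T3), and put $j=\lfloor\min(a,u)/5\rfloor+1$. If $u<u_0$, put $w=u$, all $p_i=1$, and $j=1$. In both cases there are disjoint sets $T_i\subset V$ with $|T_i|=p_i+j-1<2p_i$.

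Let $\mathcal C^0=\mathcal C$. Let $\mathcal C^i$ consist of those $x\in\mathcal C^{i-1}$ for which some $y\in\mathcal C^{i-1}$ differs from $x$ in exactly $p_i$ coordinates, all in $T_i$. Starting from a word of $\mathcal C^w$, we could make these changes in $T_w,\dots,T_1$ successively and reach a word at distance $u$. So $\mathcal C^w$ is empty, and some $\mathcal D=\mathcal C^{i-1}\setminus\mathcal C^i$ has size at least $|\mathcal C|/w$.

Apply (1) to each fibre of $\mathcal D$ over $V\setminus T_i$; for $p_i=1$ it holds trivially. Summing gives
$$|\mathcal D|\le\sum_{J\subset T_i,\ |J|=j}|\mathcal C_{V\setminus J}|.$$
So $|\mathcal C_{V\setminus J}|\ge4^{-m}|\mathcal C|$ for some $J$ of size $j$. Choose one word above each point of this projection, and take $c_0=\min(1/5,1/u_0)$.

Repeatedly removing such subcodes exhausts $\mathcal C$ within $4^nn\log n+1\le5^n$ steps. ∎

**Lemma 4.** *Let $\mathcal C\subset[n]^V$ be $a$-avoiding and let $T\subset V$. Then $\mathcal C$ can be partitioned into at most $10^n$ classes with the following property. For each class $\mathcal D$ there is a set $M$, with $T\subset M\subset V$, such that $x_T$ determines $x_M$ on $\mathcal D$ and the projection $\mathcal D_M$ is $a$-avoiding.*

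*Proof.* Choose a representative in each fibre of $\mathcal C$ over $T$. Let $x^*$ be the representative of the fibre of $x$, and let $M(x)$ be the set of coordinates on which $x$ and $x^*$ agree.

A red–blue colouring of the cells *suits* $x$ if $x\setminus x^*$ is red and $x^*\setminus x$ is blue. A random colouring suits $x$ with probability at least $4^{-n}$. So there is a list of at most $5^n$ colourings containing a suitable one for every word. Partition $\mathcal C$ according to $M=M(x)$ and the first suitable colouring.

Within a class, $x_M=x^*_M$ is determined by $x_T$. For $x,y$ in one class, the colouring shows that $x$ and $y^*$ disagree everywhere outside $M$. Thus $|x_M\cap y_M|=|x\cap y^*|\ne a$. ∎

The next lemma is an approximate analogue of the Frankl–Füredi bound [5], with only a singly exponential loss.

**Lemma 5.** *For every $\xi>0$ there is $K$ such that, for large $n$, every $a$-avoiding code of length $m\le n$ can be partitioned into at most $K^n$ classes, each with a redundant set of size at least*
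$$f(m)=\min\big(a,\tfrac25(m-a)\big)-\xi n .$$

*Proof.* Put $s=\lceil c_0\xi n\rceil$. We prove the statement for $m\le 2is/3$ by induction on $i$, with $K$ depending on $i$. Only $O_\xi(1)$ values of $i$ are needed. The statement is trivial if $f(m)\le0$, which covers $i=0$.

Suppose that the code has a redundant set $Z$ with $|Z|<f(m)$. We partition it into $2^{O(n)}$ classes, each with a redundant set of size at least $\min(f(m),|Z|+s/3)$. Starting from $Z=\emptyset$ and repeating this $O_\xi(1)$ times proves the induction step.

For each value of $x_Z$, the corresponding code on $V\setminus Z$ is $(a-|Z|)$-avoiding. Both $a-|Z|$ and $m-a$ exceed $\xi n$. So Lemma 3 splits this code into at most $5^n$ numbered classes, each with a redundant set $J\subset V\setminus Z$ of size $s$. Over all values of $x_Z$, merge the classes that have the same number and the same $J$. The set $J$ is redundant for the merged class.

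Split each merged class by Lemma 4 with $T=V\setminus(Z\cup J)$. Consider a resulting class $\mathcal D$ with its set $M$, and put $B=Z\setminus M$.

*Case 1: $|B|\le2s/3$.* The restriction $x_{T\cup B}$ determines $x_{Z\setminus B}$, hence $x_{V\setminus J}$, and hence $x$. So $(Z\setminus B)\cup J$ is redundant. Its size is at least $|Z|+s/3$.

*Case 2: $|B|>2s/3$.* Now $2s/3<m-|M|\le s+|B|\le\frac52|B|$. By induction, $\mathcal D_M$ splits into $2^{O(n)}$ classes, each with a redundant set $Z'\subset M$ of size at least $f(|M|)\ge f(m)-|B|$. Pull this partition back to $\mathcal D$. In each class, $x_{V\setminus(Z'\cup B)}$ determines $x_M$, hence $x_{V\setminus B}$, and hence $x$, because $B\subset Z$. So $Z'\cup B$ is redundant and has size at least $f(m)$. ∎

We apply Lemma 5 with $\xi\to0$ so slowly that $K^n=n^{o(n)}$. Note that $k!=n^{k-o(n)}$.

**Lemma 6.** *Every $\ell$-avoiding $\mathcal C\subset\Sigma_n$ has $|\mathcal C|\le n^{k+o(n)}$. If $|\mathcal C|\ge n^{k-o(n)}$, then there is a matching $S$ of size $t-o(n)$ with $|\mathcal C[S]|\ge n^{k-o(n)}$.*

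*Proof.* We have $k\ge2.6t$. By Lemma 5, after losing a factor $n^{o(n)}$ we may assume that $\mathcal C$ has a redundant set $Z$ with $\ell-o(n)\le|Z|\le\ell$. This proves the first assertion.

For the second, put $I=[n]\setminus Z$, so $|I|=k+o(n)$. Split $I$ into $30$ nearly equal parts $J_1,\dots,J_{30}$. The sets $T_i=I\setminus J_i$ have size at least $\frac52\ell$. Apply Lemma 4 to each $T_i$ in turn, always keeping the largest class, and call the final class $\mathcal C$ again. We obtain sets $M_i\supset T_i$, and still $|\mathcal C|\ge n^{k-o(n)}$.

A word is determined by its restriction to $I\setminus(M_i\cap J_i)$, so $|M_i\cap J_i|=o(n)$. Also
$$|\mathcal C_{M_i}|\ge|\mathcal C|\,n^{-|J_i|}\ge n^{|T_i|-o(n)}.$$
Put $d_i=|M_i|-|T_i|$. Lemma 5, applied to the $\ell$-avoiding code $\mathcal C_{M_i}$, now gives
$$d_i\ge\min\big(\ell,\tfrac25(\tfrac32\ell+d_i)\big)-o(n).$$
Hence $d_i\ge\ell-o(n)$, and so $|Z\setminus M_i|=o(n)$. Thus $Z_0=Z\cap\bigcap_iM_i$ has size $t-o(n)$, and each $x_{T_i}$ determines $x_{Z_0}$.

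For each value $S$ of $x_{Z_0}$, let $\alpha_S$ and $\alpha_{S,i}$ be the densities of the projections of $\mathcal C[S]$ to $I$ and to $T_i$. For fixed $i$ the latter projections are disjoint, so $\sum_S\alpha_{S,i}\le1$. By (T2) and the AM–GM inequality,
$$\sum_S\alpha_S^{29/30}\le\sum_S\frac1{30}\sum_i\alpha_{S,i}\le1 .$$
Therefore $\max_S\alpha_S\ge(\sum_S\alpha_S)^{30}=n^{-o(n)}$. ∎

## 5. From large intersections to exact intersections

Fix $\gamma=c_0\varepsilon/400$. A *piece* of $\mathcal F\subset\Sigma_n$ is a pair $(S,\mathcal G)$, where $S$ is a matching and $\mathcal G\subset\mathcal F(S)$ is $n^{1-\gamma}$-spread. We call $S$ its *kernel*. Its *density* is $|\mathcal G|/|\Omega(S)|$.

Write $\mu(E)=|\mathcal G[E]|/|\mathcal G|$. A matching $E$ is *poor* if $\mu(E)<n^{-(1+\gamma)|E|}$. A member of $\mathcal G$ is *typical* if, for every $j\ge1$, it has at most $n^{-\gamma j/2}\binom nj$ poor subsets of size $j$.

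There are at most $\binom njn^j$ matchings of size $j$. So a random member of $\mathcal G$ has at most $n^{-\gamma j}\binom nj$ poor $j$-subsets on average. By Markov's inequality, the proportion of atypical members is at most $\sum_{j\ge1}n^{-\gamma j/2}=o(1)$.

**Lemma 7.** *Let $(S_1,\mathcal G_1)$ and $(S_2,\mathcal G_2)$ be pieces of an $\ell$-avoiding family, with $s=\ell-|S_1\cap S_2|\ge0$. Assume one of the following:*

(i) *$s\ge\sqrt n$;*

(ii) *no member of $\mathcal G_1$ meets $S_2$, and no member of $\mathcal G_2$ meets $S_1$.*

*Then the typical members of $\mathcal G_1$ that share at least $h$ cells with some typical member of $\mathcal G_2$ have density at most $n^{-\gamma h/2}$ in $\Omega(S_1)$.*

*Proof.* If $s=0$, then (ii) holds. Applying (T1) to two colour classes of a random $3$-colouring gives disjoint $G_1\in\mathcal G_1$ and $G_2\in\mathcal G_2$. The permutations $S_i\cup G_i$ then share exactly $\ell$ cells, which is impossible. So $s\ge1$.

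Suppose that the conclusion fails. A given $h$-set lies in at most a proportion $e^nn^{-h}$ of $\Omega(S_1)$. So at least $n^{(1-\gamma)h}$ matchings of size $h$ lie in typical members of both pieces. At least $n^{(1-2\gamma)h}$ of them have the same set $D$ of rows. Let $X$ be uniform on these. Put $j=s+\lceil\varepsilon s/4\rceil$, so that $j\le\min(2s,h)$.

*Step 1: many $j$-sets are poor in neither piece.* Let $J$ be a uniform $j$-subset of $D$. By (T2) and Markov's inequality, $\mathsf H(X_J)\ge(1-4\gamma)j\log n$ for at least half of the sets $J$. By typicality, the probability over $X$ and $J$ that $X_J$ is poor in one of the pieces is at most $2n^{-\gamma j/2}(en/h)^j=o(1)$.

So we can fix $J$ such that the entropy bound holds and $X_J$ is poor in neither piece with probability at least $1/2$. Let $\mathcal E$ be the set of values of $X_J$ that are poor in neither piece. Then
$$\mathsf H(X_J)\le\log2+\tfrac12\log|\mathcal E|+\tfrac12j\log n,$$
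so $|\mathcal E|\ge\frac14n^{(1-8\gamma)j}$.

*Step 2: spread families above each $E\in\mathcal E$.* The set $E$ is disjoint from $S_1\cup S_2$. Let $\mathcal G_i'$ consist of the members of $\mathcal G_i[E]$ with fewer than $v=\lceil10\gamma j\rceil$ cells in $S_{3-i}$.

In case (ii) nothing is discarded. In case (i) we have $v\ge10\gamma\sqrt n$. By spreadness, the discarded members then form a proportion of $\mathcal G_i$ that is at most
$$\binom nvn^{-(1-\gamma)(j+v)}\le n^{-(1-\gamma)j-v/4}\le\tfrac12n^{-(1+\gamma)j}.$$
So in both cases $|\mathcal G_i'|\ge\frac12n^{-(1+\gamma)j}|\mathcal G_i|$.

Choose $C_i\supset E$ maximizing $|\mathcal G_i'[C_i]|\,n^{|C_i|/2}$. Then $\mathcal G_i'(C_i)$ is $\sqrt n$-spread, and
$$n^{-(1-\gamma)|C_i|}\ge\frac{|\mathcal G_i'[C_i]|}{|\mathcal G_i|}\ge\tfrac12n^{-(1+\gamma)j-|C_i\setminus E|/2}.$$
This gives $|C_i\setminus E|\le10\gamma j$.

*Step 3: colouring.* Colour all cells independently and uniformly with colours $0,1,2$. Call $E$ *successful* if there are $G_i\in\mathcal G_i'[C_i]$, for $i=1,2$, such that

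- $G_1\cap G_2$ is contained in $C_1\cup C_2$ and has colour $0$;
- $G_1\setminus G_2$ has colour $1$, and $G_2\setminus G_1$ has colour $2$.

Expose the colours outside $C_1\cup C_2$ first. By (T1), with probability at least $1/2$ we can choose both $G_i$ so that $G_i\setminus(C_1\cup C_2)$ has colour $i$. The remaining cells, at most $2j$ in number, then receive suitable colours with probability at least $3^{-2j}$.

Fix a colouring with at least $\frac129^{-j}|\mathcal E|$ successful sets, and fix witnesses $G_i(E)$ for them. Classify the successful sets by the data
$$Y=(G_1(E)\cap G_2(E))\setminus E,\qquad v_1=|G_1(E)\cap S_2|,\qquad v_2=|G_2(E)\cap S_1|.$$
Here $|Y|\le20\gamma j$ and $v_1,v_2\le10\gamma j$, so there are at most $2^{O(j)}n^{40\gamma j}$ classes. Some class $\mathcal E'$ therefore has size at least $2^{-O(j)}n^{(1-48\gamma)j}$.

For any $E,E'\in\mathcal E'$, the colouring gives
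$$\big|(S_1\cup G_1(E))\cap(S_2\cup G_2(E'))\big|=|S_1\cap S_2|+v_1+v_2+|Y|+|E\cap E'|.$$
So $\mathcal E'$ is an $a$-avoiding code of length $j$, where $a=s-v_1-v_2-|Y|$. We have $a\ge j/4$ and $j-a\ge\varepsilon j/8$. Lemma 3 yields
$$|\mathcal E'|\le4^jn^{(1-c_0\varepsilon/8)j}=4^jn^{(1-50\gamma)j}.$$
This contradicts the lower bound for large $n$. ∎

Call two matchings *far* if they share at most $\ell-\sqrt n$ cells. A *system* is a list of pairs $(S_i,\mathcal T_i)$, with $\mathcal T_i\subset\Omega(S_i)$, such that:

**(S1)** $|S_i|=t+o(n)$ uniformly in $i$, and no matching occurs as $S_i$ more than $n^2$ times;

**(S2)** if $S_i$ and $S_j$ are far (possibly $i=j$), then $|G\cap G'|<h$ for all $G\in\mathcal T_i$ and $G'\in\mathcal T_j$.

**Lemma 8.** *Let $\mathcal B\subset\Sigma_n$ be $\ell$-avoiding, and let $\theta=n^{-o(n)}$. There are at most $n^{o(n)}$ pieces $(S_i,\mathcal G_i)$ of $\mathcal B$, and sets $\mathcal T_i$ of typical members of $\mathcal G_i$, such that the pairs $(S_i,\mathcal T_i)$ form a system. The families $\{S_i\cup G:G\in\mathcal T_i\}$ are disjoint and cover all but at most $2\theta k!$ members of $\mathcal B$.*

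*Proof.* Start with $\mathcal R=\mathcal B$. While $|\mathcal R|>\theta k!$, Lemma 6 gives a matching $S^0$ of size $t-o(n)$ with $|\mathcal R[S^0]|\ge n^{k-o(n)}$. Choose $S\supset S^0$ maximizing $|\mathcal R[S]|\,n^{(1-\gamma)|S|}$. Then
$$n^{n-|S|}\ge|\mathcal R[S]|\ge n^{k-o(n)-(1-\gamma)|S\setminus S^0|}.$$
So $|S\setminus S^0|=o(n)$ and $|\mathcal R[S]|\ge n^{k-o(n)}$. Record the piece $(S,\mathcal R(S))$ and its set $\mathcal T$ of typical members. Remove the permutations $S\cup G$, $G\in\mathcal T$, from $\mathcal R$.

Each step removes at least half of $\mathcal R[S]$. So a kernel occurs at most $\log_2n!+1\le n^2$ times. Since $|\mathcal B|\le n^{k+o(n)}$, there are at most $n^{o(n)}$ steps.

Finally, for each ordered pair of pieces with far kernels, delete the members described in Lemma 7. This ensures (S2), and deletes at most $n^{o(n)-\gamma h/2}k!\le\theta k!$ members in total. ∎

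## 6. Couplings

For $\mathcal T\subset\Omega(S)$, let $\mathcal T^+$ be the set of members of $\Omega(S)$ at Hamming distance at most $r$ from $\mathcal T$.

**Lemma 9.** *There is $\eta=\eta(\varepsilon)$, with $0<\eta\le\min(\varepsilon/4,10^{-4})$, such that the following holds. If $|S_1|,|S_2|\le\tau n$ and $\mathcal T_i\subset\Omega(S_i)$ has density at least $e^{-3\eta n}$ for $i=1,2$, then some $G_1\in\mathcal T_1$ and $G_2\in\mathcal T_2$ share at least $h$ cells.*

*Proof.* For small $\eta$, (T4) shows that each $\mathcal T_i^+$ has density $1-o(1)$.

Put $k_i=n-|S_i|$. The two squares intersect in a rectangle whose sides are at least $k_1+k_2-n\ge k_i-\tau n$. Let $P_i$ be uniform in $\Omega(S_i)$. The number of its cells in this rectangle is hypergeometric, with mean at least
$$\frac{(k_i-\tau n)^2}{k_i}\ge\frac{(1-2\tau)^2}{1-\tau}\,n=\tau n .$$
Given their number, these cells form a uniform matching of that size in the rectangle. So we can couple $P_1$ and $P_2$ in such a way that one of the two restrictions to the rectangle contains the other.

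With probability $1-o(1)$ we then have $P_i\in\mathcal T_i^+$ for both $i$ and $|P_1\cap P_2|\ge\tau n-o(n)\ge h+2r$. Take $G_i\in\mathcal T_i$ within distance $r$ of $P_i$. ∎

**Lemma 10.** *Put $c_1=\varepsilon^2/20$. If $|S|\le n/2$ and $\mathcal T\subset\Omega(S)$ has density $\delta$, then $\mathcal T^+$ has density at least $\delta^{1-c_1}$.*

*Proof.* Identify $\Omega(S)$ with $\Sigma_m$. For a random permutation $X$, let $D(X_J)$ be the relative entropy of $X_J$ with respect to the restriction of a uniform permutation $\sigma$ to $J$. Put $f_i(x)=\sqrt{m\Pr(X_i=x)}$. The Gibbs variational inequality and (T5) give
$$\tfrac12\sum_iD(X_i)=\mathbb E\log\prod_if_i(X_i)\le D(X)+\log\mathbb E\prod_if_i(\sigma(i))\le D(X).\tag{2}$$

Now let $X$ be uniform on $\mathcal T\neq\emptyset$, and let $\Delta_j$ be the average of $D(X_J)$ over $|J|=j$. Thus $\Delta_0=0$ and $\Delta_m=\log(1/\delta)$. Apply (2) conditionally on $X_J$ and use the chain rule. This gives
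$$\Delta_{j+1}-\Delta_j\le\frac2{m-j}(\Delta_m-\Delta_j).$$
Hence
$$\Delta_m-\Delta_{m-r}\ge\Delta_m\prod_{j=0}^{m-r-1}\frac{m-j-2}{m-j}=\frac{r(r-1)}{m(m-1)}\Delta_m\ge c_1\Delta_m .$$
So some $J$ of size $m-r$ has $D(X_J)\le(1-c_1)\log(1/\delta)$. The permutations that agree on $J$ with a member of $\mathcal T$ have density at least $e^{-D(X_J)}$, and they lie in $\mathcal T^+$. ∎

For a system, let $\delta_i$ be the density of $\mathcal T_i$ in $\Omega(S_i)$, and put $w_i=(n-|S_i|)!/k!$. Thus $|\mathcal T_i|=\delta_iw_ik!$.

**Proposition 11.** *Every system satisfies the following.*

(a) $\sum_i\delta_i^{1-c_1}w_i\le e^{o(n)}$.

(b) *Suppose that $t\le(1/4-\varepsilon)n$, and let $S$ be a matching of size $t$. Let $\rho$ be the proportion of $\sigma\in\Omega(S)$ that share at least $h$ cells with some member of some $\mathcal T_i$. Then $\sum_i\delta_i^{1-c_1}w_i\le e^{o(n)}\rho$.*

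*Proof.* A *net of strength $\lambda$* consists of at most four disjoint sets of cells $Q_u$ and numbers $0\le p_u\le q_u$ such that
$$|Q_u|\le q_un,\qquad\sum_up_u^2/q_u\ge\lambda .$$
Terms with $q_u=0$ are omitted. Fix $\xi=\xi(n)$ tending to $0$ sufficiently slowly. The net *catches* a matching $P$ if $|P\cap Q_u|\ge(p_u-\xi)n$ for all $u$. It catches the index $i$ if it catches a member of $\mathcal T_i^+$.

**Step 1: a net catches little weight.** We claim that if $t\le(\lambda-\varepsilon)n$, then every net of strength $\lambda$ satisfies
$$\sum_{i\text{ caught}}w_i\le e^{o(n)}.\tag{3}$$

Let $L=\lceil8/\varepsilon\rceil$, and let $P_1,\dots,P_L$ be caught matchings. As in the Plotkin bound, Cauchy–Schwarz on each $Q_u$ gives
$$\sum_{a,b}|P_a\cap P_b|\ge L^2n\sum_u\frac{(p_u-\xi)_+^2}{q_u}\ge L^2(\lambda-8\xi)n .$$
So for some $a\ne b$ we have $|P_a\cap P_b|\ge(\lambda-8\xi-1/L)n\ge h+2r$. By (S2), there are no $L$ caught indices with pairwise far kernels. Also by (S2), no caught kernel is far from itself.

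Take a maximal set of caught indices with pairwise far kernels. Every caught kernel shares at least $t_0=\max(0,\lceil\ell-\sqrt n\rceil)$ cells with one of these fewer than $L$ kernels. All kernels have size $t_0+o(n)$. So there are at most $e^{o(n)}$ matchings $U$ of size $t_0$ such that every caught kernel contains one of them.

For fixed $U$ and $x=o(n)$, the sum of $(n-|S'|)!$ over all matchings $S'\supset U$ of size $t_0+x$ is
$$\binom{n-t_0}x(n-t_0)!\le e^{o(n)}k!.$$
Summing over $U$ and $x$, and using the multiplicity bound in (S1), proves (3).

**Step 2: symmetry.** Suppose that a group of row and column permutations preserves the distribution of a random net and acts transitively on $\mathcal O\subset\Omega(S_i)$. Suppose also that the net catches some member of $\mathcal O$ with probability at least $1/2$. Applying a uniform group element to the net and to that member shows that
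$$\Pr(i\text{ is caught})\ge\frac{|\mathcal T_i^+\cap\mathcal O|}{2|\mathcal O|}.\tag{4}$$

**Step 3: proof of (a).** Put $\kappa_1=1-\tau$, $\kappa_2=\kappa_1-\kappa_1^2=1/5$ and $\kappa_3=\kappa_2-\kappa_2^2=4/25$. Take independent uniform $\pi_1,\pi_2,\pi_3\in\Sigma_n$, and let
$$Q_u=\pi_u\setminus\bigcup_{v<u}\pi_v,\qquad q_u=1,\qquad p_u=\kappa_u^2 .$$
This is a net of strength $\tau$, because
$$\kappa_1^4+\kappa_2^4+\kappa_3^4=\frac{7+3\sqrt5}{50}+0.0016+0.00065536>0.2764>\tau .$$

Inside the square of $S_i$, fix a subsquare of side $\lfloor\kappa_1n\rfloor$. Take the cells of $\pi_1$ in it and delete their rows and columns. Do the same with $\pi_2$ in the remaining subsquare, and then with $\pi_3$.

By hypergeometric concentration, with probability $1-o(1)$ round $u$ starts with a subsquare of side $\kappa_un+o(n)$ and takes $\kappa_u^2n+o(n)$ cells. These cells all lie in $Q_u$. The resulting matching extends to a caught member of $\Omega(S_i)$.

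By (4) with $\mathcal O=\Omega(S_i)$ and Lemma 10, the index $i$ is caught with probability at least $\frac12\delta_i^{1-c_1}$. Taking expectations in (3) proves (a).

**Step 4: parameters for (b).** Let $X_0\times Y_0$ be the square of $S$, and let $X_1$ and $Y_1$ be the remaining rows and columns. Put $m_0=k/n$ and $m_1=t/n$. The *type* of $P\in\Omega(S_i)$ is the matrix $z$ with entries
$$z_{uv}=|P\cap(X_u\times Y_v)|/n,\qquad u,v\in\{0,1\}.$$
There are at most $(n+1)^4$ types. Fix one that occurs, and put
$$\kappa=\sum_{u,v}z_{uv},\quad\alpha_u=\frac{z_{u0}+z_{u1}}{m_u},\quad\beta_v=\frac{z_{0v}+z_{1v}}{m_v},\quad a=m_0\alpha_0,\quad b=m_0\beta_0 .$$
If this type occurs in $\Omega(S_i)$, then $\alpha_u$ and $\beta_v$ are the proportions of $X_u$ and $Y_v$ belonging to the square of $S_i$. We have $\kappa=m_0+o(1)$ and $\kappa,m_0\ge3/4$. Hence
$$a,b\ge\kappa-m_1\ge\tfrac12,\qquad\alpha_0,\beta_0\ge1-\frac{1-\kappa}{m_0}\ge\tfrac23 .$$

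We claim that there are $q_{uv}\ge0$ such that, with $p_{uv}=q_{uv}\alpha_u\beta_v$,
$$\sum_vq_{uv}\le m_u,\quad\sum_uq_{uv}\le m_v,\quad p_{uv}\le z_{uv}+o(1),\quad p_{00}\ge\tfrac14,\quad\sum_{u,v}q_{uv}\alpha_u^2\beta_v^2\ge\tfrac14.\tag{5}$$

*Case $z_{00}\ge3/8$.* Put $q_{uv}=z_{uv}/\max(\alpha_u,\beta_v)$, with $q_{uv}=0$ if $z_{uv}=0$. Then $p_{uv}=z_{uv}\min(\alpha_u,\beta_v)$, and the first four conditions follow directly.

For the last condition, choose $(u,v)$ with probability $z_{uv}/\kappa$. Then $\mathbb E[1/\alpha_u]$ and $\mathbb E[1/\beta_v]$ are at most $1/\kappa$. Moreover,
$$\mathbb E\big[1/\min(\alpha_u,\beta_v)\big]\le\mathbb E[1/\alpha_u+1/\beta_v-1]\le2/\kappa-1 .$$
The reciprocal of a product of three positive variables is convex. So Jensen's inequality gives
$$\sum q_{uv}\alpha_u^2\beta_v^2=\kappa\,\mathbb E\big[\alpha_u\beta_v\min(\alpha_u,\beta_v)\big]\ge\frac{\kappa^4}{2-\kappa}\ge\frac{81}{320}>\frac14 .$$

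*Case $z_{00}<3/8$.* Put $q_{11}=0$, and $q_{uv}=m_um_v$ otherwise. The first two conditions hold, and $p_{00}=ab\ge1/4$.

Since $z_{11}\ge0$, we have $z_{00}\ge a+b-\kappa$. Therefore
$$p_{00}-z_{00}\le(1-a)(1-b)-(1-\kappa)\le4m_1^2-m_1+o(1)\le o(1).$$
Also
$$z_{01}-p_{01}=a(1-\kappa+b)-z_{00}\ge m_0/2-z_{00}>0,$$
and likewise $z_{10}>p_{10}$. Finally, $\sum m_u\alpha_u=\sum m_v\beta_v=\kappa$, so
$$\sum q_{uv}\alpha_u^2\beta_v^2\ge\Big(\sum m_u\alpha_u^2\Big)\Big(\sum m_v\beta_v^2\Big)-m_1^2\ge\kappa^4-\frac1{16}\ge\frac{65}{256}>\frac14 .$$
This proves (5).

**Step 5: proof of (b).** Let $Q$ be a uniform matching with $\lfloor q_{uv}n\rfloor$ cells in each block $X_u\times Y_v$. By (5), such matchings exist, and the four parts $Q_{uv}$ form a net of strength $1/4$.

Let $\mathcal O_i$ be the set of members of $\Omega(S_i)$ of type $z$, and suppose it is nonempty. Apply hypergeometric concentration first to the rows and then to the columns of $Q_{uv}$. With probability $1-o(1)$, each $Q_{uv}$ has $p_{uv}n+o(n)$ cells in the square of $S_i$. Delete $o(n)$ of these so that at most $z_{uv}n$ remain in each block.

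The remaining matching extends to a member of $\mathcal O_i$. Indeed, the numbers of unused rows and columns of the square in each part are exactly the row and column sums of the four deficits. This member is caught. So (4) applies, with the group that preserves the blocks and the square of $S_i$.

Now complete $Q_{00}$ uniformly to $\sigma\in\Omega(S)$. By symmetry, $\sigma$ is uniform. If any index $i$ is caught, then $\sigma$ shares at least $(1/4-\xi)n-r\ge h$ cells with a member of $\mathcal T_i$. So the probability that some index is caught is at most $\rho$. By (3) and (4),
$$\sum_iw_i\frac{|\mathcal T_i^+\cap\mathcal O_i|}{2|\Omega(S_i)|}\le e^{o(n)}\rho .$$
Sum over the types and apply Lemma 10. ∎

## 7. Proof of Theorem 2(a)

We need one fact about $t$-intersecting families. Its proof is the peeling argument of [13], as refined in [12].

**Lemma 12.** *Let $\mathcal S$ be a nonempty $t$-intersecting family of matchings of size at most $t+q$, where $q=\lfloor4\eta n\rfloor$. Then either the members of $\mathcal S$ have $t$ common cells, or at most $k!/2$ permutations contain a member of $\mathcal S$.*

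*Proof.* Call a $t$-intersecting family *reduced* if every proper subset of a member meets some member in fewer than $t$ cells. Any $t$-intersecting family can be reduced by repeatedly replacing members with proper subsets.

A nonempty reduced family is either a single $t$-set, or all its members have size greater than $t$. In the second case, deleting a cell from a member shows that two members meet in exactly $t$ cells.

Let $\mathcal S_q$ be a reduction of $\mathcal S$. If it is a single $t$-set, we are done. Otherwise, for $x=q,q-1,\dots$, let $\mathcal W_x$ consist of the members of $\mathcal S_x$ of size $t+x$, and let $\mathcal S_{x-1}$ be a reduction of $\mathcal S_x\setminus\mathcal W_x$. Stop when $\mathcal S_{x-1}$ is empty or a single $t$-set. This happens at some $x\ge1$.

Let $X$ be a proper subset of a member of $\mathcal S_x$. Some $T\in\mathcal S_x$ has $|X\cap T|=t-y$ with $y\ge1$. Every member containing $X$ must contain $y$ cells of $T\setminus X$. Thus:

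(∗) Every member of $\mathcal S_x$ containing $X$ contains one of at most $\binom{x+y}y\le(x+1)^y$ supersets of $X$ of size $|X|+y$.

By downward induction on $|X|$, a set $X$ lies in at most $(x+1)^{t+x-|X|}$ members of $\mathcal W_x$.

Choose $A,B\in\mathcal S_x$ with $|A\cap B|=t$. A member that misses $j$ cells of $A\cap B$ contains at least $j$ cells of each of $A\setminus B$ and $B\setminus A$. Hence
$$|\mathcal W_x|\le\sum_{j=0}^x\binom tj\binom xj^2(x+1)^{x-j}.$$

Put $\omega=t/(k-q)<0.39$ and $\zeta=(q+1)/(k-q)<10^{-3}$. A matching of size $t+x\le t+q$ lies in at most $k!/(k-q)^x$ permutations. If the process ends with a single $t$-set, then (∗) shows that the last family $\mathcal S_x\setminus\mathcal W_x$ accounts for at most $\zeta k!$ permutations.

We sum the terms with $j=x$ separately, and use $\binom xj^2\le4^x$ for the others. The number of permutations containing a member of $\mathcal S$, divided by $k!$, is at most
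$$\zeta+(e^\omega-1)+e^{4\omega}\frac{4\zeta}{1-4\zeta}<\frac12 .\qquad∎$$

**Proof of Theorem 2(a).** Apply Lemma 8 to $\mathcal F$ with $\theta=e^{-n}$. Proposition 11(a) gives $|\mathcal F|\le e^{o(n)}k!$ and
$$\sum_{i:\ \delta_i<e^{-\eta n}}|\mathcal T_i|\le e^{-c_1\eta n+o(n)}k!.$$
Discard these indices.

We decompose each remaining $\mathcal T_i$ further. Start with $\mathcal R=\mathcal T_i$. While $|\mathcal R|\ge e^{-\eta n}|\mathcal T_i|$, choose a matching $E$ in the square of $S_i$ that maximizes
$$2^{-|E|}\,\frac{|\mathcal R(E)|}{|\Omega(S_i\cup E)|}.$$
Record $(S,\mathcal G)=(S_i\cup E,\mathcal R(E))$, and remove $\mathcal R[E]$ from $\mathcal R$.

Comparison with $E=\emptyset$ shows that $\mathcal G$ has density at least $e^{-2\eta n}$ and that $|E|\le3\eta n$. Hence $|S|\le t+4\eta n\le\tau n$. With $m=n-|S|$, maximality shows that any $x$-set lies in at most a proportion $2^x(m-x)!/m!\le(2e/m)^x$ of $\mathcal G$. So $\mathcal G$ is $(n/8)$-spread.

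The new pieces cover all but at most $e^{-cn}k!$ members of $\mathcal F$, where $c=c_1\eta/2$. We claim that their kernels form a $t$-intersecting family.

Suppose instead that two new pieces $(S,\mathcal G)$ and $(S',\mathcal G')$, possibly equal, have $s=\ell-|S\cap S'|\ge0$. If $s\ge\sqrt n$, then condition (i) of Lemma 7 holds.

If $s<\sqrt n$, then $|S\setminus S'|,|S'\setminus S|\le5\eta n$. By spreadness, at most a proportion $40\eta<1/2$ of each family meets the other kernel. Delete those members. The remaining families are $(n/16)$-spread and satisfy condition (ii).

In either case, keep only the typical members of the two families, and remove from the first the members described in Lemma 7. We obtain two families of density at least $e^{-3\eta n}$ whose cross-intersections all have size less than $h$. This contradicts Lemma 9 and proves the claim.

The covered part of $\mathcal F$ is therefore $t$-intersecting. If $|\mathcal F|\ge\frac23k!$, this part has more than $k!/2$ members, and Lemma 12 places it in a $t$-star. ∎

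## 8. Proof of Theorem 1(a)

Let $t\le(1/4-\varepsilon)n$, and let $\mathcal F$ be $\ell$-avoiding with $|\mathcal F|\ge k!$. Let $S$ be the matching of size $t$ that defines the star given by Theorem 2(a). Put
$$\mathcal A=\mathcal F(S),\qquad\mathcal B=\mathcal F\setminus\mathcal F[S],\qquad|\mathcal A|=(1-\delta)k!,\qquad|\mathcal B|=\beta k!.$$
Then
$$\delta\le\beta\le e^{-cn}.\tag{6}$$
It suffices to show that $\mathcal B$ is empty. Suppose that it is not.

Let $\pi\in\mathcal B$ have $|\pi\cap S|=t-d$, where $1\le d\le t$. Then $\pi$ has at least $k-d$ cells in the square of $S$. Let $E$ be any $d-1$ of these cells. By the derangement bound, at least $(k-d+1)!/3$ members $\sigma\in\Omega(S)$ satisfy $\sigma\cap\pi=E$. None of them is in $\mathcal A$, since $|(S\cup\sigma)\cap\pi|=\ell$.

Consequently, if $\mathcal E$ is a collection of such sets $E$, possibly from different $\pi$ but all with the same $d-1$ rows, then
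$$\delta\ge\tfrac13|\mathcal E|\,n^{-(d-1)}.\tag{7}$$
In particular, (6) and (7) force $d=\Omega(n/\log n)$. So **every member of $\mathcal B$ is far from $S$**.

After passing to a subsequence, one of the following two cases holds.

**Case 1: $\beta\le n^{-bn}$ for a constant $b>0$.** Classify the members $\pi\in\mathcal B$ by $\pi\cap S$ and by the set $Y$ of rows in which $\pi$ has a cell in the square of $S$. Take a class of size at least $4^{-n}|\mathcal B|$.

Deleting the $t-d$ common cells turns this class into a $(d-1)$-avoiding code on a set $V\supset Y$ of $k+d$ rows. By Lemma 5, a subcode of size at least $\beta n^{k-o(n)}$ has a redundant set $Z$ with $d-o(n)\le|Z|\le d$. Its projection to $V\setminus Z$ has density at least $\beta n^{-o(n)}$, and hence so does its projection to $Y\setminus Z$.

Now $|Y\setminus Z|\ge k-2d\ge t+4\varepsilon n$, so $(d-1)/|Y\setminus Z|\le1-4\varepsilon$. By (T2), the projection to some $d-1$ rows of $Y\setminus Z$ has density at least $\beta^{1-4\varepsilon}n^{-o(n)}$. By (7),
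$$\delta\ge\beta^{1-4\varepsilon}n^{-o(n)}>\beta,$$
contradicting (6).

**Case 2: $\beta=n^{-o(n)}$.** Since $\mathcal A$ has density at least $1/2$, it is $(k/2e)$-spread. So $(S,\mathcal A)$ is a piece of $\mathcal F$. We first bound the number of its atypical members.

If a $j$-matching in the square of $S$ is poor, then at least half of its $(k-j)!$ extensions are missing from $\mathcal A$. So each set of $j$ rows carries at most $2\delta n^j$ such matchings. A random member of $\mathcal A$ thus has at most $2\delta n^{-\gamma j}\binom nj$ poor $j$-subsets on average. The proportion of atypical members is therefore at most $2\delta\sum_{j\ge1}n^{-\gamma j/2}\le\delta$. Hence the set $\mathcal A^*$ of typical members has density at least $1-2\delta$ in $\Omega(S)$.

Apply Lemma 8 to $\mathcal B$ with $\theta=\beta/8$. Each kernel $S_i$ lies in a member of $\mathcal B$, so it is far from $S$. Delete from each $\mathcal T_i$ the members that share at least $h$ cells with a member of $\mathcal A^*$. By Lemma 7, this deletes at most $n^{o(n)-\gamma h/2}k!\le\beta k!/4$ members in total. The resulting system satisfies
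$$\sum_i\delta_iw_i\ge\beta/2 .$$

Lemma 9, applied to $\mathcal A^*$ and $\mathcal T_i$, shows that every $\delta_i$ is less than $e^{-\eta n}$. In Proposition 11(b) we have $\rho\le2\delta$. Therefore
$$\frac\beta2\le e^{-c_1\eta n}\sum_i\delta_i^{1-c_1}w_i\le e^{-c_1\eta n+o(n)}\cdot2\delta,$$
again contradicting (6).

Thus $\mathcal B$ is empty. Since $|\mathcal F|\ge k!$, the family $\mathcal F$ is a $t$-star. ∎
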